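# HOMOMORPHISMS FROM $OUT(F_n)$ TO $OUT(F_m)$

Claude

*Autonomous unpublished manuscript*

## Abstract

For $n\ge 11$, we find the least $m\neq n$ for which a homomorphism $Out(F_n)\to Out(F_m)$ can have more than two elements in its image. It is $m=2^n-2$. The best earlier lower bound known to us, due to Kielak [K], is quadratic in $n$. Bridson and Vogtmann asked for the least $m>n$ such that $Out(F_n)$ embeds in $Out(F_m)$. Our result shows that this number is at least exponential, and for even $n$ it determines the number up to a factor of $n$. The proof uses graphs with symmetry and Nielsen transformations, which also appear in Jensen's thesis [J], together with the work of Feighn and Handel [F-H] on abelian subgroups.

We also show, for $n\ge 11$, that Nielsen transformations are unipotent in every complex representation of $SAut(F_n)$ of dimension less than $2^n-2$. Hence the smallest set on which $SAut(F_n)$ acts nontrivially has $2^n-1$ elements.

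## Preface

Write $F_n$ for the free group with basis $x_1,\dots,x_n$. The groups $Aut(F_n)$ and $Out(F_n)$ map onto $GL_n(\mathbb Z)$, and the preimages of $SL_n(\mathbb Z)$ are denoted $SAut(F_n)$ and $SOut(F_n)$. There is an obvious inclusion of $Aut(F_n)$ in $Aut(F_{n+1})$, but it does not descend to outer automorphism groups. In their problem list [B-V2], Bridson and Vogtmann ask which groups $Out(F_m)$ contain $Out(F_n)$, and how small $m>n$ can be.

Khramtsov [Kh] proved that $m=n+1$ is impossible. Bridson and Vogtmann treated $m<n$ in [B-V1], and values of $m$ up to about $2n$ in [B-V3]. Kielak [K] proved that if $n\ge 6$, $m\ne n$ and $m<\binom n2$, then every homomorphism $Out(F_n)\to Out(F_m)$ has image of order at most two. For even $n$ he showed that the image is still finite when $m\neq n$ and $m<\binom{n+1}2$.

The known embeddings need far larger ranks. Bogopolski and Puga [B-P] and Bridson and Vogtmann [B-V3] construct them from abelian covers of graphs. By [B-V3], there is an embedding for $m=q^n(n-1)+1$ whenever $q$ is coprime to $n-1$. This left a quadratic lower bound against an exponential upper bound.

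We prove the following for every $n\ge 11$:

> **If $m\ne n$ and $m<2^n-2$, then every homomorphism $Out(F_n)\to Out(F_m)$ has image of order at most two. For $m=2^n-2$ this is false.**

In particular, if $e(n)$ is the least $m>n$ for which there is an embedding, then $e(n)\ge 2^n-2$, and
$$2^n-2\ \le\ e(n)\ \le\ (n-1)2^n+1\qquad\text{for even } n\ge 12 .$$
We do not find the exact value of $e(n)$, and we do not treat $n\le 10$.

A sharp result of this kind has to account for actions on finite sets, since a permutation group acts on a graph with two vertices. Baumeister, Kielak and Pierro [B-K-P] gave an exponential lower bound for the degree of a nontrivial action of $SAut(F_n)$. It falls short of the degree $2^n-1$ of the action on the nonzero vectors of $\mathbb F_2^n$. Corollary 6.2 closes this gap for $n\ge 11$.

Some remarks on the method and earlier work may help the reader. Jensen [J], using work of Krstić, computes the Farrell cohomology of $Aut(F_n)$ from local information. He realizes finite subgroups on graphs, studies their fixed point sets, and describes their normalizers by Nielsen transformations that pull the ends of some petals of a rose around the others. Similar transformations appear in our proof. The transformations that pull all the ends around a single petal form a lattice. This lattice and the centralizer of one Nielsen transformation let us determine how $SOut(F_n)$ acts on $H_1(F_m)$. The fixed point set of one graph symmetry then forces $m=n$.

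The plan of first finding the action on homology and then testing it on a finite subgroup is also that of [B-V3] and [K]. Bounding a dimension by counting weights of an abelian subgroup goes back at least to Landazuri and Seitz [L-S]. The new ingredients are the classification of weights in Part II and the restriction on commuting subgroups in Part III.

All representations are complex and finite dimensional. When only one representation is under discussion, we use the same symbol for a group element and the operator by which it acts.

# Part I. Homomorphisms and graphs with symmetry

## Chapter 1. Nielsen transformations

Automorphisms act on the left. Thus $g\phi g^{-1}$ has the same formula in the basis $(gx_i)$ as $\phi$ has in the basis $(x_i)$. Basis elements not mentioned in a formula are fixed.

By the *Nielsen transformations* we mean
$$\rho_{ij}:x_i\mapsto x_ix_j,\qquad \lambda_{ij}:x_i\mapsto x_jx_i\qquad(i\ne j).$$
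For $A\subseteq\{1,\dots,n\}$, let $G_A$ be the subgroup generated by those with $i,j\in A$. It is a copy of $SAut(F_{|A|})$, and $G_A$ commutes with $G_B$ when $A$ and $B$ are disjoint.

Suppose $|A|\ge3$. Then the Nielsen transformations in $G_A$ are conjugate to one another, and $G_A$ is perfect (see [G]). The group $G_A$ is also generated by involutions: if $i,j,k$ are distinct and $\epsilon$ inverts $x_j$ and $x_k$, then $\epsilon$ and $\rho_{ij}\epsilon$ both have order two.

Set $r=n-1$. For integers $a_j,b_j$, let $[a_1,b_1;\dots;a_r,b_r]$ be the automorphism
$$x_j\mapsto x_n^{-a_j}\,x_j\,x_n^{b_j}\qquad(1\le j\le r).$$
These automorphisms form a subgroup $\Lambda\cong\mathbb Z^{2r}$ of $SAut(F_n)$. For a word $w$ not involving $x_j$, we also write
$$\gamma_{j,w}:x_j\mapsto w^{-1}x_jw .$$
So $\gamma_{j,x_n}$ is the element of $\Lambda$ with $a_j=b_j=1$ and all other coordinates zero.

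**Lemma 1.1.**

1. *Conjugation by a signed permutation of $x_1,\dots,x_r$ permutes the pairs $(a_j,b_j)$, and interchanges the two entries of each pair whose generator is inverted.*
2. *Let $\sigma=\lambda_{21}$, and let $*$ stand for any choice of the remaining coordinates. Then*
$$\sigma\,[a,b;\,a,c;\,*]\,\sigma^{-1}=[a,b;\,b,c;\,*].$$

**Proof.** If $x\mapsto x_n^{-a}xx_n^{b}$, then $x^{-1}\mapsto x_n^{-b}x^{-1}x_n^{a}$. This gives the first statement. The automorphism $[a,b;b,c;*]$ sends $x_1x_2$ to $x_n^{-a}x_1x_2x_n^{c}$. In the basis $(\sigma x_i)$ it therefore has the formula of $[a,b;a,c;*]$. $\square$

We will need two facts whose proofs are postponed. They are Theorem 6.1 in Part II and Proposition 7.3 in Part III.

**Fact 1.2.** *Let $n\ge 11$. In a representation of $SAut(F_n)$ of dimension less than $2^n-2$, every Nielsen transformation is unipotent.*

**Fact 1.3.** *Let $n\ge 6$, and let $SAut(F_n)\to Out(F_m)$ be a homomorphism for which the Nielsen transformations are unipotent on $H_1(F_m;\mathbb C)$. Then on $H_1(F_m;\mathbb C)$ we have*
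$$(g-1)(h-1)=0\qquad\text{for all } g\in G_{\{1,2\}},\ h\in G_{\{3,\dots,n\}} .$$

## Chapter 2. Centralizers and the action on homology

Throughout this chapter $n\ge 11$ and $m<2^n-2$, and we are given a homomorphism $SOut(F_n)\to Out(F_m)$. Put
$$H=H_1(F_n;\mathbb C),\qquad V=H_1(F_m;\mathbb C).$$
We regard $V$ as a representation of $SAut(F_n)$ on which inner automorphisms act trivially. Facts 1.2 and 1.3 both apply to it.

**Lemma 2.1.** *Every Nielsen transformation $\rho$ satisfies $(\rho-1)^2=0$ on $V$.*

**Proof.** The centralizer $C$ of $\rho_{12}$ in $SAut(F_n)$ acts on $(\rho_{12}-1)V$. Let $N\lhd C$ be the kernel of this action. By Fact 1.3, $N$ contains $G_{\{3,\dots,n\}}$.

Let $u\in\langle x_1,x_2\rangle$ be fixed by $\rho_{12}$. For $j\ge3$, the automorphism $\theta_{j,u}:x_j\mapsto x_ju$ lies in $C$. Since
$$\theta_{4,u}\,\rho_{34}\,\theta_{4,u}^{-1}=\rho_{34}\,\theta_{3,u},$$
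we have $\theta_{3,u}\in N$. That is, $(\theta_{3,u}-1)(\rho_{12}-1)=0$.

Taking $u=x_2$ gives
$$(\rho_{32}-1)\rho_{12}=\rho_{32}-1 .$$
Now take $u=x_1x_2x_1^{-1}$, and replace the basis element $x_3$ by $y=x_3x_1$. Both $\rho_{12}$ and $\theta_{3,u}$ send $y$ to $yx_2$. Hence the pair $(\theta_{3,u},\rho_{12})$ is conjugate in $SAut(F_n)$ to the pair $(\rho_{32},\rho_{12}\rho_{32})$, and so
$$(\rho_{32}-1)(\rho_{12}\rho_{32}-1)=0 .$$
The last two displayed equations give $(\rho_{32}-1)^2=0$. All Nielsen transformations are conjugate, so the lemma follows. $\square$

**Lemma 2.2.** *The action on $V$ factors through $SL_n(\mathbb Z)$.*

**Proof.** The group $\Lambda$ is generated by commuting Nielsen transformations, which are unipotent on $V$. So there are commuting nilpotent operators $A_j,B_j$ such that $[a_1,b_1;\dots;a_r,b_r]$ acts as $\exp\sum_j(a_jA_j+b_jB_j)$.

Write $\sigma=1+S$. By Lemma 2.1, $S^2=0$. For an operator $Y$, put
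$$\Delta Y=\sigma Y\sigma^{-1}-Y=SY-YS-SYS .$$
Then $\Delta^2Y=-2SYS$. Taking logarithms in Lemma 1.1(2) gives
$$\Delta(A_1+A_2)=-A_2,\qquad \Delta B_1=A_2,\qquad \Delta B_2=0,$$
and $\Delta A_j=\Delta B_j=0$ for $j\ge3$.

Let $\epsilon$ invert $x_3$ and $x_n$. Then $\epsilon B_1\epsilon=-B_1$, while Fact 1.3 gives $\epsilon S=S\epsilon=S$. Therefore $SB_1S=-SB_1S$, so that $SB_1S=0$ and
$$\Delta A_2=\Delta^2B_1=0 .$$
It follows that $\Delta(A_j+B_j)=0$ for every $j$. In other words, $\sigma$ commutes on $V$ with every $\gamma_{j,x_n}$.

Signed permutations of $x_1,\dots,x_r$ of determinant one permute the $\gamma_{j,x_n}$ transitively. The conjugates of $\sigma$ by these signed permutations generate $G_{\{1,\dots,r\}}$. So this whole group commutes on $V$ with each $\gamma_{j,x_n}$. As it contains the signed permutations just mentioned, all the $\gamma_{j,x_n}$ act by the same operator $\gamma$.

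The product of the $\gamma_{j,x_n}$ is an inner automorphism, so $\gamma^r=1$. Since $\gamma$ is unipotent, $\gamma=1$.

By a theorem of Magnus [M], the kernel of $Aut(F_n)\to GL_n(\mathbb Z)$ is the normal closure of $\gamma_{1,x_n}$. This element commutes with the inversion of $x_1$, so it has the same normal closure in $SAut(F_n)$. $\square$

**Proposition 2.3.** *The representation $V$ is a direct sum of copies of $H$, of its dual $H^*$, and of the trivial representation.*

**Proof.** For $n\ge3$, a homomorphism $SL_n(\mathbb Z)\to GL_m(\mathbb Q)$ agrees on a subgroup of finite index with an algebraic representation of $SL_n$ [B-M-S, §16]. In our case both representations send elementary matrices to unipotent operators. A unipotent operator is determined by any of its positive powers, so the two representations agree on all of $SL_n(\mathbb Z)$.

Thus $V$ is a sum of irreducible algebraic representations. By Lemma 2.1, the restriction of $V$ to a root subgroup $SL_2$ has only summands of dimension one and two. Every highest weight $(\nu_1\ge\dots\ge\nu_n)$ therefore has $\nu_1-\nu_n\le1$, and every irreducible summand of $V$ is an exterior power $\bigwedge^kH$.

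If $2\le k\le n-2$, then $(\rho_{12}-1)(\rho_{34}-1)$ does not kill $x_1\wedge x_3\wedge x_5\wedge\dots\wedge x_{k+2}$. So Fact 1.3 excludes these values of $k$. $\square$

## Chapter 3. Graphs with $\mathbb Z/6$-symmetry

Graphs in this chapter are finite and connected. We subdivide them so that no symmetry under consideration inverts an edge. Homology has complex coefficients.

**Lemma 3.1.** *Let $g$ be an automorphism of a graph $\Gamma$, and let $t$ be its trace on $H_1(\Gamma)$. If $g$ has no fixed point, then $t=1$. Otherwise $t\le\dim H_1(\Gamma)^g$.*

**Proof.** By the Lefschetz formula, the fixed subgraph $\Gamma^g$ has Euler characteristic $1-t$. This settles the first case. If $\Gamma^g$ is not empty, then $t\le\dim H_1(\Gamma^g)$. The first homology of a subgraph injects into that of the graph, so $H_1(\Gamma^g)\subseteq H_1(\Gamma)^g$. $\square$

**Lemma 3.2.** *Let $n\ge 11$. There is a finite group $K=K_0\rtimes\langle g\rangle$ with a homomorphism $K\to SOut(F_n)$ such that, on $H^{K_0}$, the element $g$ has trace $1$ and fixes no nonzero vector.*

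**Proof.** Let $T$ be a bipartite tree with $u\ge1$ white vertices and $v\ge1$ black vertices. Let $\langle g\rangle=\mathbb Z/6$. In $\langle g\rangle\times T$, identify $(h,x)$ with $(hg^3,x)$ for each white vertex $x$, and with $(hg^2,x)$ for each black vertex $x$. Call the result $\Gamma$.

The graph $\Gamma$ is connected, because $g^2$ and $g^3$ generate $\langle g\rangle$. It has $3u+2v$ vertices and $6(u+v-1)$ edges, so its rank is $3u+4v-5$. Taking $u=1$ or $u=3$, we obtain every even rank that is at least $6$.

The automorphism $g$ has no fixed point, so its trace on $H_1(\Gamma)$ is $1$. The quotient of $\Gamma$ by $g$ is a tree, so $g$ fixes no nonzero vector of $H_1(\Gamma)$. When the rank is even, the eigenvalue $-1$ must then have even multiplicity, and $g$ has determinant one.

If $n$ is even, take $\Gamma$ of rank $n$ and let $K_0$ be trivial.

If $n$ is odd, take $\Gamma$ of rank $n-3$. Attach a loop at each of the three vertices lying over one white vertex. Extend $g$ so that it permutes these loops and $g^3$ fixes them pointwise. Let $K_0\cong(\mathbb Z/2)^2$ consist of the automorphisms that fix $\Gamma$ and reverse an even number of the loops. Every element of $K_0\rtimes\langle g\rangle$ has determinant one on the homology of the new graph, and $H^{K_0}=H_1(\Gamma)$. $\square$

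## Chapter 4. Homomorphisms of $Out(F_n)$

**Theorem 4.1.** *Let $n\ge 11$, $m\neq n$ and $m<2^n-2$. Then every homomorphism $SOut(F_n)\to Out(F_m)$ is trivial. Consequently, every homomorphism $Out(F_n)\to Out(F_m)$ has image of order at most two.*

**Proof.** Since $SOut(F_n)$ is perfect, we may assume $m\ge2$. In the decomposition of $V$ given by Proposition 2.3, let $a$ be the number of summands isomorphic to $H$ or $H^*$, and let $c$ be the number of trivial summands. Then $m=an+c$.

Take $K$ as in Lemma 3.2. Since $K$ is finite and $H$ is defined over $\mathbb R$, the representations $H$ and $H^*$ of $K$ are isomorphic. Hence $g$ has trace $a+c$ on $V^{K_0}$, and its fixed subspace there has dimension $c$.

Every finite subgroup of $Out(F_m)$ is realized by a group of automorphisms of a finite connected graph of rank $m$ (Culler [C]). So $K$ acts on a graph $\Gamma'$ with $H_1(\Gamma')\cong V$. The element $g$ acts on the quotient $\Gamma'/K_0$, whose first homology is $V^{K_0}$. By Lemma 3.1,
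$$a+c=1\qquad\text{or}\qquad a+c\le c .$$
If $a\ge1$, this forces $a=1$ and $c=0$, so that $m=n$. Therefore $a=0$, and $SOut(F_n)$ acts trivially on $V$.

The kernel of $Out(F_m)\to GL_m(\mathbb Z)$ is torsion free [B-T]. As $SOut(F_n)$ is generated by involutions, its image is trivial. $\square$

**Corollary 4.2.** *If $n\ge11$ and $Out(F_n)$ embeds in $Out(F_m)$ with $m>n$, then $m\ge 2^n-2$.*

# Part II. Unipotence of Nielsen transformations

## Chapter 5. Systems of weights

In this chapter a *pair* is an element $(\alpha,\beta)$ of $\mathbb C^*\times\mathbb C^*$. To *flip* a pair is to interchange its entries. A *weight* of length $r$ is a sequence of pairs
$$\chi=(\chi_1,\dots,\chi_r),\qquad \chi_j=(\alpha_j,\beta_j).$$
It is *trivial* if all its pairs are $(1,1)$. Signed permutations act on weights by permuting and flipping the pairs. Define
$$L(\chi)=(\alpha_1,\ \beta_1\alpha_2,\ \beta_2;\ \chi_3,\dots,\chi_r),$$
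$$R(\chi)=(\alpha_1\alpha_2,\ \beta_1,\ \beta_2;\ \chi_3,\dots,\chi_r).$$

**Definition 5.1 (System).** *A system of length $r\ge3$ is a finite multiset $\mathcal X$ of weights of length $r$ such that:*

- *(S1) $\mathcal X$ is invariant under signed permutations of determinant one.*
- *(S2) The multisets $L(\mathcal X)$ and $R(\mathcal X)$ are equal.*

Weights are always counted with multiplicity. By (S1), we may permute and flip pairs as we like, at the cost of possibly flipping one further pair of our choice.

Suppose $r\ge4$ and $v$ is a pair. Let $\mathcal X_v$ be the multiset of all $(\chi_1,\dots,\chi_{r-1})$ with $\chi\in\mathcal X$ and $\chi_r=v$. This is a system of length $r-1$.

The pairs $(1,1)$ and $(-1,-1)$ are called *even*, and the pairs $(1,-1)$ and $(-1,1)$ are called *odd*. A weight is even, or odd, if all of its pairs are. A weight is *regular* if it is even or odd, and a system is regular if all of its weights are. Signed permutations preserve these notions. Note that an irregular weight contains two pairs which already form an irregular weight of length two.

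Our aim is to show that a system with few weights is regular.

**Lemma 5.2.** *In a regular system of length $r\ge3$, the $2^r-1$ nontrivial even weights all have the same multiplicity, and so do the $2^r$ odd weights.*

**Proof.** A regular weight is determined by $(\alpha_1,\dots,\alpha_r)\in\{\pm1\}^r$ together with its parity, and the parity can be read from $\chi_3$. For regular weights $\chi$ and $\chi'$, the equation $L(\chi)=R(\chi')$ holds exactly when $\chi'$ has the parity of $\chi$ and
$$(\alpha_1',\dots,\alpha_r')=(\alpha_1\alpha_2,\alpha_2,\dots,\alpha_r).$$
By (S2), multiplicities are invariant under this transvection.

Flips act trivially on even weights. The transvection and the permutations generate $GL_r(\mathbb F_2)$, which is transitive on the nontrivial even weights.

On odd weights, a flip changes the sign of one $\alpha_j$. So two odd weights with the same value of $\alpha_1\cdots\alpha_r$ have the same multiplicity. The transvection changes this value when $\alpha_2=-1$. $\square$

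**Lemma 5.3.** *If at most two distinct pairs occur in the weights of a system of length $r\ge3$, then the system is regular.*

**Proof.** The set of pairs that occur is closed under flipping. Suppose first that it is $\{(\alpha,\beta),(\beta,\alpha)\}$ with $\alpha\ne\beta$. Since $r\ge 3$, condition (S1) shows that $(\alpha_1,\alpha_2)$ takes all four values in $\{\alpha,\beta\}^2$. By (S2), every product $\alpha_1\alpha_2$ lies in $\{\alpha,\beta\}$. This set is therefore a subgroup of $\mathbb C^*$ of order two, and all the weights are odd.

Otherwise $\alpha_j=\beta_j$ always. Then the second entry of every $L(\chi)$ is the product of the first and third. By (S2) the same holds for every $R(\chi)$, which says that $\alpha_2^2=1$. By symmetry, all the weights are even. $\square$

Let $I(r)$ be the least number of irregular weights in a system of length $r$ that is not regular.

**Lemma 5.4.** *We have $I(4)\ge4$, and for $r\ge5$,*
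$$I(r)\ \ge\ \min\{\,3I(r-1),\ r(2^{r-1}-1)\,\}.$$

**Proof.** First let $r=4$, and consider the orbit of an irregular weight under the group in (S1). If its pairs are not all equal up to flipping, the orbit has at least four elements. If they are equal up to flipping and have distinct entries, it has at least eight. So we are done unless each irregular weight consists of four copies of a pair $v=(\zeta,\zeta)$ with $\zeta\ne\pm1$. In that case $\mathcal X_v$ contradicts Lemma 5.3.

Now let $\mathcal X$ be a system of length $r\ge5$ that is not regular. Let $\mathcal P$ be the set of pairs $v$ for which $\mathcal X_v$ is not regular. By (S1), the set $\mathcal P$ is closed under flipping and has the following property:

$(\dagger)$ If $\chi\in\mathcal X$ is still irregular after $\chi_j$ is deleted, then $\chi_j\in\mathcal P$.

In particular $\mathcal P$ is not empty. If $|\mathcal P|\ge3$, then $\mathcal X$ has at least $3I(r-1)$ irregular weights. So assume $|\mathcal P|\le2$. We proceed in four steps.

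1. *The pairs in $\mathcal P$ are all even or all odd.* Suppose $v\in\mathcal P$ has an entry other than $\pm1$. Any weight containing $v$ is irregular, so by $(\dagger)$ all pairs occurring in $\mathcal X_v$ lie in $\mathcal P$. Lemma 5.3 then makes $\mathcal X_v$ regular, a contradiction. Hence every pair in $\mathcal P$ is even or odd. If one is odd, then it and its flip exhaust $\mathcal P$.

2. Call a pair a *defect* if it does not have the parity of $\mathcal P$. This includes pairs that are neither even nor odd. *Every irregular $\chi\in\mathcal X$ contains exactly one defect.* It contains at least one, say $\chi_j$. Two of its pairs already form an irregular weight, so by $(\dagger)$ at least $r-2$ of its pairs lie in $\mathcal P$. If we delete $\chi_k$ for any $k\ne j$, there remain both the defect $\chi_j$ and a pair in $\mathcal P$. By $(\dagger)$, $\chi_k\in\mathcal P$.

3. *Suppose that some irregular weight is nontrivial after its defect is deleted.* Move the defect $v$ to the last position. Since $v\notin\mathcal P$, the system $\mathcal X_v$ is regular. It contains a nontrivial weight with the parity of $\mathcal P$, and by Lemma 5.2 it contains at least $2^{r-1}-1$ such weights. Each of them extends to an irregular weight of $\mathcal X$ whose defect is in position $r$. By symmetry and step 2, $\mathcal X$ has at least $r(2^{r-1}-1)$ irregular weights.

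4. *The remaining case does not occur.* In that case $\mathcal P$ is even, and every irregular weight consists of one defect and $r-1$ copies of $(1,1)$. Consider only the weights with $\chi_3=\dots=\chi_r=(1,1)$, and omit these pairs from the notation. Condition (S2) holds for this submultiset. Each of its weights either is even or has exactly one pair different from $(1,1)$.

   By (S1), one of these weights is $\chi=((1,1),(\xi,\eta))$, where $(\xi,\eta)$ is a defect and $\xi\neq1$. By (S2) there is a weight $\chi'$ with $R(\chi')=L(\chi)=(1,\xi,\eta)$, so that $\beta_1'=\xi$ and $\beta_2'=\eta$. If $\eta\ne1$, then $\chi'$ must be even. This gives $(\xi,\eta)=(-1,-1)$, which is not a defect. Hence $\eta=1$.

   The weights $((\xi,1),(1,1))$ and $((1,1),(\xi,1))$ have the same multiplicity $\mu>0$, and $R$ sends both to $(\xi,1,1)$. For an even weight the three entries of $L$ have product $1$, so $L$ sends no even weight to $(\xi,1,1)$. Of the other weights, $L$ sends only $((\xi,1),(1,1))$ there. Thus $(\xi,1,1)$ has multiplicity $\mu$ in the image of $L$ and at least $2\mu$ in the image of $R$. This contradicts (S2). $\square$

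**Proposition 5.5.** *For $r\ge10$, a system of length $r$ with fewer than $2^{r+1}$ weights is regular.*

**Proof.** For $r\ge5$ we have $r(2^{r-1}-1)\ge2^{r+1}$. Lemma 5.4 and induction therefore give
$$I(r)\ge\min\{4\cdot3^{r-4},\ 2^{r+1}\}\qquad(r\ge4).$$
Since $4\cdot3^6>2^{11}$, the minimum is $2^{r+1}$ for $r\ge10$. $\square$

## Chapter 6. The unipotence theorem

We will use two results about $SL_n(\mathbb F_2)$, both valid for $n\ge5$.

- (Steinberg [S].) The group is presented by generators $t_{ij}$, for $i\ne j$, and the relations
$$t_{ij}^2=1,\qquad [t_{ij},t_{jk}]=t_{ik}\ \ (i\neq k),\qquad [t_{ij},t_{kl}]=1\ \ (j\ne k,\ i\ne l).$$
- (Tiep and Zalesskii [T-Z].) Its nontrivial complex representations have dimension at least $2^n-2$.

For an invertible operator $g$, write $g^{ss}$ for the semisimple part of its multiplicative Jordan decomposition. It is a polynomial in $g$.

**Theorem 6.1.** *Let $n\ge11$, and let $V$ be a representation of $SAut(F_n)$ with $\dim V<2^n-2$. Then every Nielsen transformation is unipotent on $V$.*

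**Proof.** Let $r=n-1$. Identify a weight $\chi$ with the character
$$[a_1,b_1;\dots;a_r,b_r]\longmapsto\prod_j\alpha_j^{a_j}\beta_j^{b_j}$$
of $\Lambda$. Decompose $V$ into generalized eigenspaces for $\Lambda$, and let $\mathcal X$ be the resulting multiset of $\dim V$ weights. The two parts of Lemma 1.1 give (S1) and (S2). So $\mathcal X$ is a system, and by Proposition 5.5 it is regular.

Anything we learn about $\Lambda$ holds equally for its conjugates in $SAut(F_n)$. There are two cases.

*Case 1. Some weight is odd.* We show that this is impossible.

We have $\dim V<2^r+(2^r-1)$. So by Lemma 5.2, each odd weight has multiplicity one and all other weights are trivial. An odd weight takes the value $-1$ on every $\gamma_{j,x_n}$. It follows that $\gamma_{j,x_n}^{ss}$ is a nontrivial involution which does not depend on $j$. Moreover, $\gamma_{j,x_n}$ itself acts as $-1$ on the $(-1)$-eigenspace of this involution, because that space is a sum of one-dimensional generalized eigenspaces of $\Lambda$.

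The same statements hold for
$$\tau_k=\gamma_{j,x_k}^{ss}\quad(j\ne k)\qquad\text{and}\qquad \tau=\gamma_{j,x_1x_2}^{ss}\quad(j\ge3).$$
The $\tau_k$ commute with one another, since $\gamma_{i,x_k}$ and $\gamma_{j,x_l}$ commute when $i,j,k,l$ are distinct.

Consider the relation
$$\gamma_{3,x_1}\,\gamma_{3,x_2}=\gamma_{3,x_1x_2}.$$
Computing $\tau_1,\tau_2,\tau$ with $j=4$ shows that they commute with the three terms of this relation, and hence with each other. On the $(-1)$-eigenspace of any one of these involutions, the corresponding term is the scalar $-1$. The relation then shows that the other two involutions are negatives of each other there. So $\tau_1\tau_2\tau=1$ on each of the three $(-1)$-eigenspaces. This also holds on the common fixed space, and therefore $\tau=\tau_1\tau_2$.

Now $\rho_{12}$ conjugates $\gamma_{3,x_1}$ to $\gamma_{3,x_1x_2}$, so it conjugates $\tau_1$ to $\tau_1\tau_2$. It commutes with $\tau_k$ for $k\neq1$, as one sees by choosing $j\notin\{1,2,k\}$. The corresponding statements hold for every $\rho_{ij}$.

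Hence the set of joint eigenvalues of $(\tau_1,\dots,\tau_n)$ in $\{\pm1\}^n$ is invariant under $GL_n(\mathbb F_2)$. It contains a nontrivial element, so $\dim V\ge2^n-1$. This is a contradiction.

*Case 2. All weights are even.* Then $\rho_{ij}$ and $\lambda_{ij}$ have the same semisimple part $t_{ij}$, and $t_{ij}^2=1$. We check the other Steinberg relations.

Suppose $j\ne k$ and $i\ne l$. Then $\rho_{ij}$ commutes with $\lambda_{kl}$, also when $i=k$. So $t_{ij}$ commutes with $t_{kl}$.

Next apply Lemma 1.1(2) with $(a,b,c)=(0,1,0)$ and $(a,b,c)=(0,0,1)$, and take semisimple parts. This gives
$$\sigma t_{1n}\sigma^{-1}=t_{1n}t_{2n},\qquad \sigma t_{2n}\sigma^{-1}=t_{2n}.$$
Thus $\sigma^2$ commutes with $t_{1n}$. Write $\sigma=t_{21}u$ for the Jordan decomposition. Then $\sigma^2=u^2$, and the unipotent operator $u$ is a polynomial in $u^2$. So $u$ commutes with $t_{1n}$, and
$$t_{21}\,t_{1n}\,t_{21}=t_{1n}t_{2n}.$$
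This is the relation $[t_{21},t_{1n}]=t_{2n}$. Conjugating by signed permutations gives it for all triples of distinct indices.

The $t_{ij}$ therefore define a representation of $SL_n(\mathbb F_2)$ on $V$. Its dimension is less than $2^n-2$, so it is trivial. Hence every $t_{ij}$ equals $1$. $\square$

**Corollary 6.2.** *For $n\ge11$, the smallest set on which $SAut(F_n)$ acts nontrivially has $2^n-1$ elements.*

**Proof.** The nonzero vectors of $\mathbb F_2^n$ form such a set. Suppose the group acts on a set with at most $2^n-2$ elements. By Theorem 6.1, the Nielsen transformations are unipotent on the space of functions with sum zero. They also have finite order there, so they act trivially on this space and hence on the set. They generate $SAut(F_n)$. $\square$

# Part III. Commuting subgroups of $Out(F_m)$

## Chapter 7. Eigenvalues of commuting outer automorphisms

It remains to prove Fact 1.3. It fails for general linear representations, for example $\bigwedge^2H$, so the proof must use the free group $F_m$. We need the following result, which is Theorem 7.2 of [F-H] combined with the definition of the group $\mathcal D(\phi)$ in §6 of that paper.

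**Theorem 7.1 (Feighn–Handel).** *Every abelian subgroup of $Out(F_m)$ has a subgroup of finite index contained in a group $\mathcal D(\phi)$ of the following form.*

*The element $\phi$ is represented by a homotopy equivalence $f:\Gamma\to\Gamma$ of a marked graph, preserving a filtration by subgraphs $\emptyset=\Gamma_0\subset\dots\subset\Gamma_N=\Gamma$. The group $\mathcal D(\phi)$ is generated by outer automorphisms represented by maps $f':\Gamma\to\Gamma$ with this property: for each $i$ there is an integer $k_i\ge0$ such that $f'(E)$ is the tightened path $f^{k_i}_\#(E)$ for every edge $E$ of $\Gamma_i$ not in $\Gamma_{i-1}$.*

As before, let $V=H_1(F_m;\mathbb C)$.

**Lemma 7.2.** *Let $g,h\in Out(F_m)$ commute, and let $(\lambda,\mu)$ be a joint eigenvalue of $(g,h)$ on $V$. Then $\lambda$ and $\mu$ generate a virtually cyclic subgroup of $\mathbb C^*$.*

**Proof.** Apply Theorem 7.1 to $\langle g,h\rangle$. The subspaces $H_1(\Gamma_i)$ form a filtration of $V$ that is invariant under $\mathcal D(\phi)$. The quotient $H_1(\Gamma_i)/H_1(\Gamma_{i-1})$ embeds in the cellular chain group $C_1(\Gamma_i,\Gamma_{i-1})$, where $f'$ acts as $f^{k_i}$. So $\mathcal D(\phi)$ acts on each quotient by powers of $\phi$. The character of $\langle g,h\rangle$ given by $(\lambda,\mu)$ therefore has cyclic image on a subgroup of finite index. $\square$

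**Proposition 7.3.** *Let $n\ge6$, and let $SAut(F_n)\to Out(F_m)$ be a homomorphism for which the Nielsen transformations are unipotent on $V$. Then $(g-1)(h-1)=0$ on $V$ for all $g\in G_{\{1,2\}}$ and $h\in G_{\{3,\dots,n\}}$.*

**Proof.** Let $A$ and $B$ be disjoint sets of three indices. Every composition factor of $V$ under $G_A\times G_B$ has the form $V_1\otimes V_2$, with $V_1$ irreducible for $G_A$ and $V_2$ irreducible for $G_B$.

**Claim 7.4.** *One of $V_1$ and $V_2$ is trivial.*

**Proof.** Suppose neither is. Some Nielsen transformation $u\in G_A$ acts nontrivially on $V_1$. By Burnside's theorem the image of $G_A$ spans $End(V_1)$, so there is $g_0\in G_A$ such that $(u-1)g_0$ has nonzero trace on $V_1$. As $u$ is unipotent,
$$P(k)=\operatorname{tr}(u^kg_0\mid V_1)$$
is a polynomial in $k$. It is not constant, since $P(1)\ne P(0)$.

The same argument shows that the traces of $G_B$ on $V_2$ are unbounded. Fix an element of $G_B$ having an eigenvalue $\mu$ on $V_2$ with $|\mu|>1$.

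Let $\lambda$ be an eigenvalue on $V_1$ of any element of $G_A$. By Lemma 7.2, there are integers $s\ge1$ and $t$ with $\lambda^s=\mu^t$. Put $j=\lfloor t/s\rfloor$ and $\nu=\lambda\mu^{-j}$. Both $\lambda$ and $\mu$ are eigenvalues of matrices in $GL_m(\mathbb Z)$, so $\nu$ is an algebraic integer of degree at most $m^2$.

We have $\nu^s=\mu^{t'}$ with $0\le t'<s$. So the Galois conjugates of $\nu$ are bounded in modulus by the largest modulus of a conjugate of $\mu$. There are only finitely many algebraic integers of bounded degree with bounded conjugates. Hence there is a finite set $\Phi\subset\mathbb C^*$ such that all eigenvalues of all elements of $G_A$ on $V_1$ lie in $\Phi\cdot\mu^{\mathbb Z}$.

For $1\le k\le N$, the operator $u^kg_0$ and its inverse have norm $O(N^m)$. Its eigenvalues $\nu\mu^j$ therefore have $|j|=O(\log N)$. It follows that $P$ takes $O((\log N)^m)$ distinct values on $\{1,\dots,N\}$. But a nonconstant polynomial takes at least $N/\deg P$ values there. This is a contradiction for large $N$. $\square$

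Let $h\in G_B$ be an involution. The subspace $(h-1)V$ is the $(-1)$-eigenspace of $h$, and it is invariant under $G_A$. It has a filtration whose quotients are the spaces $V_1\otimes(h-1)V_2$. By the claim, $G_A$ acts trivially on each of them. So $G_A$ acts on $(h-1)V$ through a nilpotent group, and since $G_A$ is perfect it acts trivially. Thus $(g-1)(h-1)=0$ for all $g\in G_A$.

Finally, fix $g\in G_{\{1,2\}}$. The elements $h\in G_{\{3,\dots,n\}}$ with $(g-1)(h-1)=0$ form a subgroup, namely the kernel of the action on $(g-1)V$. Let $B\subseteq\{3,\dots,n\}$ have three elements. Since $n\ge6$, we can choose a three-element set $A\supset\{1,2\}$ disjoint from $B$. So the subgroup contains all the involutions of $G_B$. As $B$ varies, these involutions generate $G_{\{3,\dots,n\}}$. $\square$

This proves Fact 1.3 and completes the proof of Theorem 4.1.

# Appendix. On the rank $m=2^n-2$

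We check that the bound in Theorems 4.1 and 6.1 cannot be raised.

**Theorem A.1.** *For $n\ge3$ and $m=2^n-2$, there is a homomorphism $Out(F_n)\to Out(F_m)$ with image isomorphic to $SL_n(\mathbb F_2)$. Under it, the Nielsen transformations are not unipotent on $H_1(F_m;\mathbb C)$.*

**Proof.** Let $\Theta$ be the graph with two vertices, joined by one edge for each nonzero vector of $\mathbb F_2^n$. Its rank is $2^n-2$. The group $SL_n(\mathbb F_2)$ permutes the edges and acts faithfully on $H_1(\Theta)$, so it embeds in $Out(F_m)$. Compose this embedding with the surjection $Out(F_n)\to SL_n(\mathbb F_2)$. Each Nielsen transformation then acts on homology with order two. $\square$

For a numerical example, take $n=12$. The results of [K] exclude an embedding of $Out(F_{12})$ in $Out(F_m)$ for $12<m<78$. Theorem 4.1 excludes it for $12<m<4094$. At $m=4094$ there is a homomorphism with nonabelian finite image, and [B-V3] gives an embedding at $m=45057$.

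# Bibliography

[B-M-S] H. Bass, J. Milnor and J.-P. Serre, *Solution of the congruence subgroup problem for $SL_n$ $(n\ge3)$ and $Sp_{2n}$ $(n\ge2)$*, Publ. Math. IHÉS 33 (1967).

[B-K-P] B. Baumeister, D. Kielak and E. Pierro, *On the smallest non-abelian quotient of $Aut(F_n)$*, Proc. London Math. Soc. 118 (2019).

[B-T] G. Baumslag and T. Taylor, *The centre of groups with one defining relator*, Math. Ann. 175 (1968).

[B-P] O. Bogopolski and D. Puga, *Embedding the outer automorphism group $Out(F_n)$ of a free group of rank $n$ in the group $Out(F_m)$ for $m>n$*, Algebra and Logic 41 (2002).

[B-V1] M. Bridson and K. Vogtmann, *Homomorphisms from automorphism groups of free groups*, Bull. London Math. Soc. 35 (2003).

[B-V2] M. Bridson and K. Vogtmann, *Automorphism groups of free groups, surface groups and free abelian groups*, Proc. Sympos. Pure Math. 74 (2006).

[B-V3] M. Bridson and K. Vogtmann, *Abelian covers of graphs and maps between outer automorphism groups of free groups*, Math. Ann. 353 (2012).

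[C] M. Culler, *Finite groups of outer automorphisms of a free group*, Contemp. Math. 33 (1984).

[F-H] M. Feighn and M. Handel, *Abelian subgroups of $Out(F_n)$*, Geom. Topol. 13 (2009).

[G] S. Gersten, *A presentation for the special automorphism group of a free group*, J. Pure Appl. Algebra 33 (1984).

[J] C. A. Jensen, *Cohomology of $Aut(F_n)$*, Ph.D. thesis, Cornell University, 1998; arXiv, December 2001.

[Kh] D. Khramtsov, *Outer automorphisms of free groups*, in Group-theoretic investigations (Russian), Sverdlovsk, 1990.

[K] D. Kielak, *Outer automorphism groups of free groups: linear and free representations*, J. London Math. Soc. 87 (2013).

[L-S] V. Landazuri and G. Seitz, *On the minimal degrees of projective representations of the finite Chevalley groups*, J. Algebra 32 (1974).

[M] W. Magnus, *Über $n$-dimensionale Gittertransformationen*, Acta Math. 64 (1935).

[S] R. Steinberg, *Générateurs, relations et revêtements de groupes algébriques*, Colloq. Théorie des Groupes Algébriques, Brussels, 1962.

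[T-Z] P. H. Tiep and A. Zalesskii, *Minimal characters of the finite classical groups*, Comm. Algebra 24 (1996).
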